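\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\from}{\colon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\VCone}{VCone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Vertical lines, Jacobians, and Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\HH_n$ be the Heisenberg group of dimension $2n+1$. We show that the preimages of vertical lines under a quasiconformal map of $\HH_n$ depend only on the Jacobian of the map. This holds for all quasiconformal maps when $n\ge 2$. When $n=1$ we assume that the horizontal Jacobian does not change sign.

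The first part concerns measure-preserving maps. We prove that a measure-preserving quasiconformal homeomorphism of $\HH_n$ is the lift of a bi-Lipschitz symplectic or antisymplectic map of $\R^{2n}$. On contact manifolds, such homeomorphisms conjugate the Reeb flows. Thus Reeb dynamics is a bi-Lipschitz invariant of a contact manifold viewed as a metric measure space, and Moser's theorem has no quasiconformal analogue.

The second part concerns the prescribed Jacobian equation. Densities of class $C^{1,1}$ are locally quasiconformal Jacobians, and this fails in $C^{1,\beta}$ for every $\beta<1$. A $C^{1,1}$ density equal to $1$ near infinity is the Jacobian of a global quasiconformal map exactly when its Reeb flow has no bounded orbit. For $n\ge2$ we also relate the verticality of the images of vertical lines to the distortion of volume, and show that bi-Lipschitz bijections between lattices asymptotically preserve the cosets of the center.
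\end{abstract}

\maketitle

\section{Introduction}

The vertical lines of the Heisenberg group $\HH_n=\R^{2n}\times\R$ are the cosets of its center $\langle Z\rangle$, that is, the fibers of the projection $\pi\from\HH_n\to\R^{2n}$. The metric does not hold them in place. Antonelli and Young \cite{AY} showed that curves which are nearly vertical at every scale can have fractional dimension. They also built contact diffeomorphisms $f$ of $\HH_1$, uniformly close to the identity, for which the fibers of $\pi\circ f$ have almost no $2$--dimensional measure on average. The building block of that construction is a contact diffeomorphism that does not preserve volume.

This paper shows that distortion of volume is the only way to bend vertical lines, even for quasiconformal maps. For smooth maps this is an exercise in contact geometry. For quasiconformal or bi-Lipschitz maps the exercise cannot be repeated. A bi-Lipschitz map is \emph{a priori} only $\frac12$--H\"older along vertical lines in Euclidean coordinates. Its Pansu differential preserves the center whether or not the map preserves vertical lines.

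If $f$ is quasiconformal, then at almost every point its Pansu differential multiplies $Z$ by a nonzero number $J^H_f$, which we call the \emph{horizontal Jacobian}. When $n=1$ this is the horizontal Jacobian of \cite{AY}. The volume derivative of $f$ is $J_f=|J^H_f|^{n+1}$. We call $f$ \emph{admissible} if it is quasiconformal and either
\begin{itemize}
\item $n\ge 2$, or
\item $n=1$ and $J_f^H$ has one sign almost everywhere on each component of the domain.
\end{itemize}
So for $n\ge 2$ every quasiconformal map is admissible. We have not been able to remove the sign condition for $n=1$, and we do not know whether it is needed.

\begin{thm}\label{thm:main}
Let $f$ be an admissible map on a connected open set $U\subset\HH_n$, and suppose that $J_f=1$ almost everywhere. Then $J_f^H$ is almost everywhere equal to a constant $\epsilon\in\{1,-1\}$, and
\begin{equation}\label{eq:main}
f(pZ^t)=f(p)Z^{\epsilon t}
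\end{equation}
whenever the vertical segment from $p$ to $pZ^t$ lies in $U$. If $f$ is a homeomorphism of $\HH_n$, then
\begin{equation}\label{eq:lift}
f(x,z)=(g(x),\epsilon z+S(x)),
\end{equation}
where $g$ is a bi-Lipschitz homeomorphism of $\R^{2n}$ that multiplies the symplectic form by $\epsilon$ almost everywhere, and $S$ is locally Lipschitz.
\end{thm}

We call quasiconformal maps of the form \eqref{eq:lift} \emph{lifts}. The theorem implies a uniqueness statement for arbitrary Jacobians, with no regularity assumption.

\begin{cor}\label{cor:unique}
Let $f_1$ and $f_2$ be admissible homeomorphisms of $\HH_n$ with $J_{f_1}=J_{f_2}$ almost everywhere. Then $f_2\circ f_1^{-1}$ is a lift, so $\pi\circ f_1$ and $\pi\circ f_2$ have the same fibers. If $f_1=f_2$ outside a compact set, then $f_1=f_2$.
\end{cor}

In particular, a compactly supported admissible map is determined by its Jacobian. Nothing like this is true in $\R^N$ for $N\ge2$.

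The corollary also settles the equality case of the inequality behind the construction in \cite{AY}. Let $f$ be admissible, bi-Lipschitz, and equal to the identity outside a ball $B$. By the coarea formula of \cite[Theorem 1.1]{AYcoarea}, with the normalization used there, and by Jensen's inequality,
\[
\int_{\R^{2n}}\cH^2\big((\pi\circ f)^{-1}(v)\cap B\big)\ud v=\int_B J_f^{n/(n+1)}\le |B|.
\]
Equality forces $J_f=1$. So every such $f$ other than the identity strictly decreases the average measure of the fibers.

Theorem~\ref{thm:main} is local, and it extends to contact manifolds. A contact form $\alpha$ on a manifold of dimension $2n+1$ defines a measure $\mu_\alpha=|\alpha\wedge(\mathrm d\alpha)^n|$ and a Reeb flow $\phi^t_\alpha$. On a cooriented contact manifold, every smooth positive measure is $\mu_\alpha$ for exactly one positive contact form $\alpha$.

\begin{thm}\label{thm:reeb}
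Let $(M,\alpha)$ and $(M',\alpha')$ be connected manifolds with contact forms. Let $f\from M\to M'$ be an admissible homeomorphism with $f_*\mu_\alpha=\mu_{\alpha'}$. Then there is an $\epsilon\in\{1,-1\}$ such that
\[
f\circ\phi_\alpha^t=\phi_{\alpha'}^{\epsilon t}\circ f .
\]
Moreover, $f$ is locally bi-Lipschitz for Riemannian metrics on $M$ and $M'$, and $f^*\alpha'=\epsilon\alpha$ almost everywhere.
\end{thm}

In dimension at least $5$, then, a contact Carnot--Carath\'eodory metric known only up to bi-Lipschitz equivalence, together with a smooth measure, determines a flow up to time reversal. The periods and the entropy of this flow are invariants of the metric measure space. By contrast, Moser \cite{Moser} showed that the only invariant of a smooth measure on a closed connected manifold under diffeomorphisms is its total mass.

\begin{cor}\label{cor:examples}\leavevmode
\begin{enumerate}
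\item On the standard contact sphere $S^{2n+1}$ there is a smooth one-parameter family of smooth positive measures with equal total mass, no two of which are related by an admissible homeomorphism.
\item Let $N$ and $N'$ be closed connected oriented manifolds of negative curvature and dimension at least $3$, with $N$ locally symmetric. If there is a quasiconformal homeomorphism between their unit tangent bundles that preserves the Liouville measures, then $N$ and $N'$ are isometric.
\end{enumerate}
\end{cor}

\smallskip

The second part of the paper treats the equation $J_f=w$. In Euclidean space, every positive H\"older function is locally the Jacobian of a diffeomorphism \cite{DM}. In $\HH_n$ the equation behaves like a transport equation instead. Let $\theta$ be the standard contact form on $\HH_n$, and let $R_w$ be the Reeb field of $w^{1/(n+1)}\theta$; see \eqref{eq:reeb}. We write $w\in C^1_H$ if $w$ and its horizontal derivatives are continuous, and $w\in C^{1,1}_H$ if these derivatives are also locally Lipschitz.

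\begin{thm}\label{thm:jacobian}
Let $w$ be a positive function on a connected open set $U\subset\HH_n$.
\begin{enumerate}
\item\label{it:char} Suppose that $w\in C^1_H$ and that $f$ is an admissible map on $U$ with $J_f=w$. Then $J^H_f$ has constant sign $\epsilon$, and the curves $t\mapsto f^{-1}(qZ^{\epsilon t})$ are integral curves of $R_w$. In particular, they are $C^1$ curves.
\item\label{it:local} If $w\in C^{1,1}_H$, then every point of $U$ has a neighborhood on which $w$ is the Jacobian of an admissible bi-Lipschitz map.
\item\label{it:global} Suppose that $U=\HH_n$, that $w\in C^{1,1}_H$, and that $w=1$ outside a compact set. Then $w$ is the Jacobian of an admissible homeomorphism of $\HH_n$ if and only if $R_w$ has no bounded orbit. In that case the homeomorphism can be chosen bi-Lipschitz.
\end{enumerate}
\end{thm}

Eliashberg and Hofer \cite[Theorem 2]{EH} proved that a smooth contact form on $\R^3$ which is standard near infinity and has no periodic Reeb orbit is diffeomorphic to the standard form. Hence for $n=1$ and smooth $w$, the condition in (\ref{it:global}) says exactly that $R_w$ has no \emph{periodic} orbit. For $n\ge2$ there can be bounded orbits without periodic ones \cite{GRZ}.

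The regularity in (\ref{it:local}) is sharp on the H\"older scale, and the obstruction in (\ref{it:global}) occurs for densities close to $1$.

\begin{prop}\label{prop:sharp}\leavevmode
\begin{enumerate}
\item There is a positive function on $\HH_n$, of Euclidean class $C^{1,\beta}$ for every $\beta<1$, which is not the Jacobian of an admissible map on any nonempty open set.
\item There are smooth positive functions, equal to $1$ outside a fixed compact set and tending to $1$ in $C^\beta$ for every $\beta<1$, none of which is the Jacobian of an admissible homeomorphism of $\HH_n$.
\end{enumerate}
\end{prop}

Finally, Theorem~\ref{thm:main} is stable, and its stable form involves the vertical curves of \cite{AY}. Put $\VCone_\lambda=\{(x,z):|z|\ge\lambda|x|^2\}$. A set $E$ is \emph{$\lambda$--vertical} if $p^{-1}q\in\VCone_\lambda$ for all $p,q\in E$. Say that $f$ is \emph{$\delta$--balanced} if $|f(B)|\le(1+\delta)|f(B')|$ whenever $B$ and $B'$ are intersecting balls of equal radius.

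\begin{thm}\label{thm:curves}
Let $n\ge 2$ and $K\ge1$. The following hold for $K$--quasiconformal homeomorphisms $f$ of $\HH_n$.
\begin{enumerate}
\item Given $\lambda>0$, there is a $\delta=\delta(n,K,\lambda)>0$ such that if $f$ is $\delta$--balanced, then $f$ sends every vertical line to a $\lambda$--vertical curve.
\item Given $\delta>0$, there is a $\lambda=\lambda(n,K,\delta)$ such that if $f$ sends every vertical line to a $\lambda$--vertical curve, then $f$ is $\delta$--balanced.
\end{enumerate}
\end{thm}

Proposition~\ref{prop:quant} gives an explicit estimate of this kind for bi-Lipschitz maps, valid for all $n\ge1$. There is also a consequence at large scales.

\begin{cor}\label{cor:lattices}
Let $n\ge 2$, and let $b\from\Gamma\to\Gamma'$ be a bijection between lattices of $\HH_n$ that is bi-Lipschitz for the word metrics. Then
\[
\sup_{\gamma\in\Gamma}\big|\pi(b(\gamma Z^t))-\pi(b(\gamma))\big|=o(\sqrt t)\qquad\text{as $t\to\infty$ with $Z^t\in\Gamma$.}
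\]
\end{cor}

For general quasi-isometries the trivial bound $O(\sqrt t)$ cannot be improved. To see this, take a compactly supported contact diffeomorphism that bends a vertical line, and place dilated copies of it in disjoint balls of growing radius.

\subsection{Methods}
The idea is to recover the vertical direction from horizontal derivatives and the measure alone. Let $\{u,v\}$ be the symplectic product of the horizontal gradients of $u$ and $v$. Integration by parts gives
\[
\int\{v,u\}=n\int u\,Zv .
\]
The left side makes sense for Lipschitz functions, and a quasiconformal map multiplies the bracket by $J^H_f$. When the sign of $J^H_f$ is known to be constant, this identifies the pullback of $Z$.

The volume derivative does not record that sign. For odd $n$ the topological degree does not record it either, so it might oscillate at all scales. We get around this with an integral that is quadratic in the bracket and therefore insensitive to the sign. Its invariance gives a conservation law for $\mathrm du\wedge\mathrm dv$, where $u$ and $v$ are pullbacks of Poisson commuting functions on $\R^{2n}$. A commutation identity turns this law into $Z(\mathrm du\wedge\mathrm dv)=0$. Applying the result to both $u$ and $u^2$ shows that $Zu=0$. Independent commuting functions exist only when $n\ge2$, which explains the extra hypothesis for $n=1$.

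To solve $J_f=w$ we compare the Reeb flow with the vertical flow in the distant past, as with the wave operators of scattering theory. Theorem~\ref{thm:curves} and Corollary~\ref{cor:lattices} follow from Theorem~\ref{thm:main} by compactness.

\subsection{Structure}
Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:measure} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:unique}. Theorem~\ref{thm:reeb} and Corollary~\ref{cor:examples} are proved in Section~\ref{sec:reeb}. Section~\ref{sec:jacobian} proves Theorem~\ref{thm:jacobian} and Proposition~\ref{prop:sharp}, and ends with a discussion of earlier work. Section~\ref{sec:curves} proves Theorem~\ref{thm:curves} and Corollary~\ref{cor:lattices}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{The Heisenberg groups and general notation}
Let $\omega(x,x')=\sum_{i,j}\omega_{ij}x_ix_j'$ be the standard symplectic form on $\R^{2n}$. Thus $\omega_{i,n+i}=-\omega_{n+i,i}=1$ for $1\le i\le n$, the other entries vanish, and
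\begin{equation}\label{eq:orth}
\sum_k\omega_{ki}\omega_{kj}=\delta_{ij}.
\end{equation}
The group law of $\HH_n$ is $(x,z)(x',z')=(x+x',z+z'+\frac12\omega(x,x'))$. We write $\pi(x,z)=x$, $Z^t=(0,t)$, and $s_r(x,z)=(rx,r^2z)$. Lebesgue measure is denoted by $|\cdot|$, and $Q=2n+2$. The fields
\[
X_j=\partial_{x_j}+\tfrac12\omega(x,e_j)\partial_z,\qquad Z=\partial_z
\]
are left-invariant and divergence-free, and
\begin{equation}\label{eq:comm}
[X_i,X_j]=\omega_{ij}Z,\qquad \sum_{i,j}\omega_{ij}X_iX_j=nZ .
\end{equation}

We use the Kor\'anyi metric $d(p,q)=\|p^{-1}q\|$, where $\|(x,z)\|^4=|x|^4+16z^2$. It is bi-Lipschitz equivalent to the Carnot--Carath\'eodory metric, which is a length metric. On $\HH_n$, ``Lipschitz'' refers to $d$ unless we say otherwise. The constants implicit in $\lesssim$ depend only on $n$.

Write $\nabla u=(X_1u,\dots,X_{2n}u)$. A continuous function is locally Lipschitz if and only if its distributional gradient $\nabla u$ is locally bounded. Mollification by averaging left translates commutes with each $X_j$. So every locally Lipschitz $u$ is a locally uniform limit of smooth functions $u_k$ with $\nabla u_k\to\nabla u$ in $L^2_\loc$.

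The \emph{horizontal bracket} is
\[
\{u,v\}=\sum_{i,j}\omega_{ij}X_iu\,X_jv .
\]
Let $u$ and $v$ be locally Lipschitz, with $v$ compactly supported. Integration by parts and \eqref{eq:comm} give
\begin{equation}\label{eq:parts}
\int\{v,u\}=n\int u\,Zv\quad\text{if $v$ is smooth,}\qquad
\int\{v,u\}=-n\int v\,Zu\quad\text{if $u$ is smooth.}
\end{equation}

\subsection{Quasiconformal maps}
A homeomorphism $f$ between open subsets of $\HH_n$ is \emph{$K$--quasiconformal} if, at every point $p$,
\[
\limsup_{r\to0}\frac{\max\{d(f(p),f(q)):d(p,q)=r\}}{\min\{d(f(p),f(q)):d(p,q)=r\}}\le K .
\]
Bi-Lipschitz maps are quasiconformal. We rely on the following facts from \cite{Pansu,KR,HK,HKST}.

\begin{enumerate}
\item[(Q1)] Inverses and compositions of quasiconformal maps are quasiconformal.
\item[(Q2)] At almost every $p$, the maps $q\mapsto s_{1/r}(f(p)^{-1}f(p\,s_r(q)))$ converge as $r\to0$ to an automorphism $(x,z)\mapsto(Ax,J^H_fz)$. Here $\omega(A\cdot,A\cdot)=J_f^H\omega$ and $\|A\|^2\le C(n,K)|J^H_f|$.
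\item[(Q3)] For every Borel set $E$ we have $|f(E)|=\int_EJ_f$, where $J_f=|J_f^H|^{n+1}$.
\item[(Q4)] If $u$ is locally Lipschitz, then the distributional gradient of $u\circ f$ is $A^T(\nabla u)\circ f\in L^Q_\loc$.
\item[(Q5)] A sequence of $K$--quasiconformal homeomorphisms of $\HH_n$ with $f_k(\0)=\0$ and $\|f_k(Z^1)\|=1$ has a subsequence converging locally uniformly to a quasiconformal homeomorphism of $\HH_n$.
\end{enumerate}

Admissible maps are closed under inversion and composition. If $J_f$ is locally bounded above and away from zero, then $f$ is locally bi-Lipschitz, by (Q2) and (Q4) applied to distance functions. The relation in (Q2) also holds for $A^T$, so (Q4) gives
\begin{equation}\label{eq:chain}
\{u\circ f,v\circ f\}=J^H_f\cdot\{u,v\}\circ f\qquad\text{almost everywhere.}
\end{equation}
At each point $p$ as in (Q2),
\begin{equation}\label{eq:sign}
z\big(f(p)^{-1}f(pZ^t)\big)=J_f^H(p)\,t+o(t)\qquad\text{as $t\to0^+$.}
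\end{equation}

\begin{lemma}\label{lem:volume}
Let $B$ be a ball, and let $f_k$ be embeddings that converge uniformly on a neighborhood of $\overline B$ to a quasiconformal map $f$. Then $|f_k(B)|\to|f(B)|$.
\end{lemma}
\begin{proof}
Let $q\notin f(\partial B)$. By the stability of the degree, for large $k$ we have $q\in f_k(B)$ if and only if $q\in f(B)$. Since $|f(\partial B)|=0$ by (Q3), dominated convergence applies.
\end{proof}

\subsection{Contact forms and Reeb fields}
The Reeb field of a contact form $\alpha$ is the vector field $R$ with $\alpha(R)=1$ and $\mathcal L_R\alpha=0$. Its flow preserves $\mu_\alpha$. For the standard form $\theta=\mathrm dz-\frac12\omega(x,\mathrm dx)$, the Reeb field is $Z$, and $\mu_\theta$ is $n!$ times Lebesgue measure.

For a positive function $w\in C^1_H$, put $h=w^{-1/(n+1)}$ and define the continuous vector field $R_w$ by
\begin{equation}\label{eq:reeb}
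R_wu=h\,Zu+\{u,h\}.
\end{equation}
If $w$ is smooth, then $\mathcal L_{R_w}\theta=(Zh)\theta$ and $R_wh=hZh$. So $R_w$ is the Reeb field of $\theta/h$, and its flow preserves the measure $w\ud p$. In coordinates, the integral curves of $R_w$ solve
\begin{equation}\label{eq:ode}
\dot x=c,\qquad \dot z=h+\tfrac12\omega(x,c),\qquad\text{where } c_i=\sum_j\omega_{ij}X_jh .
\end{equation}
By \eqref{eq:orth}, $\omega(c,\xi)=\nabla h\cdot\xi$ for every $\xi\in\R^{2n}$.

By Darboux's theorem, every contact form equals $\theta$ in suitable local coordinates. A homeomorphism of contact manifolds is called quasiconformal, or admissible, if it is so locally in these charts. For closed manifolds this agrees with quasiconformality for Carnot--Carath\'eodory metrics.

\section{Measure-preserving maps and vertical lines}\label{sec:measure}

Here we prove Theorem~\ref{thm:main}. By a \emph{box} we mean a product $V\times I$ of an open ball in $\R^{2n}$ and an open interval. The first lemma handles maps whose sign is known. We state it for variable Jacobians for use in Section~\ref{sec:jacobian}.

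\begin{lemma}\label{lem:onesign}
Let $f$ be quasiconformal on $U$ with $J_f=w$, where $w\in C^1_H$ is positive. Suppose that $J^H_f$ has constant sign $\epsilon$. Then the curves $t\mapsto f^{-1}(qZ^{\epsilon t})$ are integral curves of $R_w$.
\end{lemma}
\begin{proof}
The map $f$ is locally bi-Lipschitz, and $J^H_f=\epsilon/h$. Take $u\in C^\infty(U)$ and $v'\in C_c^\infty(f(U))$. Then $u'=u\circ f^{-1}$ and $v=v'\circ f$ are locally Lipschitz. By \eqref{eq:parts}, \eqref{eq:chain}, and a change of variables,
\[
n\int u'\,Zv'=\int\{v',u'\}=\epsilon\int h^{-n}\{v,u\}.
\]
Since $u$ is smooth and $h\in C^1_H$, we may move the derivative off $v$:
\[
\int h^{-n}\{v,u\}=-\int v\big(nh^{-n}Zu+\{h^{-n},u\}\big)=-n\int v\,w\,R_wu=-n\int v'\,(R_wu)\circ f^{-1}.
\]
Hence $Z(u\circ f^{-1})=\epsilon\,(R_wu)\circ f^{-1}$ as distributions. The functions $u\circ f^{-1}$ and $(R_wu)\circ f^{-1}$ are continuous, so the equation holds in the classical sense along every vertical line. Now let $u$ run over the coordinate functions.
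\end{proof}

The next lemma shows that it is enough to control the horizontal components of a map.

\begin{lemma}\label{lem:descend}
Let $f$ be quasiconformal on a box, and suppose that $\pi\circ f$ does not depend on $z$. Then $J^H_f$ is almost everywhere equal to a constant $c$, and $f(x,z)=(g(x),cz+S(x))$ for some continuous $g$ and $S$.
\end{lemma}
\begin{proof}
Write $f=(F,H)$. By (Q4) applied to the coordinate functions,
\begin{equation}\label{eq:contact}
X_jH=\tfrac12\omega(F,X_jF).
\end{equation}
The right side does not depend on $z$, so $X_jZH=ZX_jH=0$ for all $j$. A distribution annihilated by all the $X_j$ is constant, so $ZH=c$. This gives the form of $f$, and \eqref{eq:sign} gives $J_f^H=c$.
\end{proof}

We now prepare the argument that does not use the sign. For locally Lipschitz functions $u$ and $v$, define locally bounded functions $a_{ij}=a_{ij}(u,v)$ and distributions $D_j=D_j(u,v)$ by
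\[
a_{ij}=X_iu\,X_jv-X_ju\,X_iv,\qquad D_j=\sum_{k,i}\omega_{ki}X_ka_{ij}.
\]

\begin{lemma}\label{lem:identity}
For all locally Lipschitz $u$ and $v$,
\begin{equation}\label{eq:identity}
(n-1)Za_{ij}=X_iD_j-X_jD_i+\omega_{ij}Z\{u,v\}
\end{equation}
as distributions. If $u$ and $v$ are smooth and $Zu=Zv=\{u,v\}=0$, then $D_j=0$ for all $j$.
\end{lemma}
\begin{proof}
Suppose first that $u$ and $v$ are smooth, and let $b_j=Zu\,X_jv-X_ju\,Zv$. By the product rule and \eqref{eq:comm},
\[
D_j=nb_j+\sum_{k,i}\omega_{ki}\big(X_iu\,X_kX_jv-X_kX_ju\,X_iv\big).
\]
Substitute $X_kX_j=X_jX_k+\omega_{kj}Z$. The terms containing $X_jX_k$ add up to $-X_j\{u,v\}$. By \eqref{eq:orth}, the terms containing $Z$ add up to $-b_j$. Therefore
\begin{equation}\label{eq:Dj}
D_j=(n-1)b_j-X_j\{u,v\},
\end{equation}
which proves the last assertion. Next, the product rule gives
\[
X_ib_j-X_jb_i=Za_{ij}+Zu\,[X_i,X_j]v-[X_i,X_j]u\,Zv=Za_{ij}.
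\]
Multiplying by $n-1$ and using \eqref{eq:Dj}, we obtain \eqref{eq:identity}.

In general, mollify $u$ and $v$. The functions $a_{ij}$ and $\{u,v\}$ then converge in $L^1_\loc$. Since \eqref{eq:identity} is a linear differential relation among these functions, it passes to the limit.
\end{proof}

For locally Lipschitz functions $\sigma,\tau,u,v$, with $\sigma$ compactly supported, let
\begin{equation}\label{eq:T}
\begin{aligned}
T(\sigma,\tau;u,v)&=\int\big(\{\sigma,u\}\{\tau,v\}-\{\sigma,v\}\{\tau,u\}\big)\\
&=\int\sum_{i,j,k,l}\omega_{ki}\,\omega_{lj}\,a_{ij}\,X_k\sigma\,X_l\tau .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:T}
If $u$ and $v$ are smooth and $Zu=Zv=\{u,v\}=0$, then $T(\sigma,\tau;u,v)=0$ for all $\sigma$ and $\tau$.
\end{lemma}
\begin{proof}
By mollification we may take $\sigma$ and $\tau$ smooth. Let $c_{kl}=\sum_{i,j}\omega_{ki}\omega_{lj}a_{ij}$. Integrating by parts,
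\[
T(\sigma,\tau;u,v)=-\int\sigma\Big(\sum_{l,j}\omega_{lj}D_j\,X_l\tau+\sum_{k,l}c_{kl}X_kX_l\tau\Big).
\]
The first sum vanishes by Lemma~\ref{lem:identity}. The matrix $(c_{kl})$ is antisymmetric. So by \eqref{eq:comm} and \eqref{eq:orth} the second sum equals
\[
\frac12\sum_{k,l}c_{kl}\omega_{kl}Z\tau=\frac12\sum_{i,j}\omega_{ij}a_{ij}Z\tau=\{u,v\}Z\tau=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $f$ is locally bi-Lipschitz and $|J^H_f|=1$ almost everywhere. Let $F=\pi\circ f$, and fix a box in $U$. We claim that $F$ does not depend on $z$ in this box. For $n=1$ this follows from Lemma~\ref{lem:onesign}, because $R_1=Z$.

Let $n\ge2$. Let $\varphi$ and $\psi$ be smooth functions on $\HH_n$ that depend only on $x$ and satisfy $\{\varphi,\psi\}=0$. Put $u=\varphi\circ f$ and $v=\psi\circ f$. Then $\{u,v\}=0$ almost everywhere by \eqref{eq:chain}. Since $(J_f^H)^2=1$ and $f$ preserves measure, \eqref{eq:chain} and Lemma~\ref{lem:T} give
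\[
T(\sigma,x_l;u,v)=T(\sigma\circ f^{-1},x_l\circ f^{-1};\varphi,\psi)=0
\]
for every $\sigma\in C_c^\infty(U)$ and every $l$. By \eqref{eq:T}, this says that $\sum_j\omega_{lj}D_j(u,v)=0$ for every $l$. So all the $D_j(u,v)$ vanish. As $n-1\ne0$, Lemma~\ref{lem:identity} yields
\begin{equation}\label{eq:Za}
Z\,a_{ij}(\varphi\circ f,\psi\circ f)=0\qquad\text{for all $i,j$.}
\end{equation}

Fix an index $k$. Because $n\ge2$, there is an $m\neq k$ with $\omega_{km}=0$. Let $a$ be the matrix $(a_{ij}(F_k,F_m))$. Apply \eqref{eq:Za} with $(\varphi,\psi)=(x_k,x_m)$ and with $(\varphi,\psi)=(x_k^2/2,x_m)$. We find that both $a$ and $F_ka$ agree almost everywhere on the box with functions of $x$ alone. The vectors $\nabla F_k$ and $\nabla F_m$ are two rows of the invertible matrix $A$, so $a\neq0$ almost everywhere. Hence $F_k$ agrees almost everywhere with a function of $x$. By continuity $F_k$ does not depend on $z$, which proves the claim.

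By Lemma~\ref{lem:descend}, on each box $J^H_f$ is a constant $\epsilon=\pm1$ and
\begin{equation}\label{eq:localform}
f(x,z)=(g(x),\epsilon z+S(x)).
\end{equation}
Since $U$ is connected, $\epsilon$ is the same for all boxes. Covering a vertical segment by boxes gives \eqref{eq:main}. By (Q4) and \eqref{eq:contact},
\begin{equation}\label{eq:gS}
Dg=A,\qquad \mathrm dS=\tfrac12\omega(g,\mathrm dg)-\tfrac\epsilon2\omega(x,\mathrm dx).
\end{equation}
The matrix $A$ is bounded by (Q2). So $g$ and $S$ are locally Lipschitz in the Euclidean sense, and $g^*\omega=\epsilon\omega$ almost everywhere.

If $f$ is a homeomorphism of $\HH_n$, then \eqref{eq:localform} holds globally and $g$ is Lipschitz. The same applies to $f^{-1}$, so $g$ is a bi-Lipschitz homeomorphism.
\end{proof}

By composing with a dilation, we see that Theorem~\ref{thm:main} also covers admissible maps with any constant Jacobian. For these, \eqref{eq:main} holds with $\epsilon$ replaced by a nonzero constant.

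\begin{proof}[Proof of Corollary~\ref{cor:unique}]
The map $f=f_2\circ f_1^{-1}$ is admissible and preserves measure, so it is a lift. Suppose that it is the identity outside a compact set. Then $\epsilon=1$, and for any $p$ and large $t$ we have $f(p)=f(pZ^t)Z^{-t}=p$.
\end{proof}

\section{Reeb flows on contact manifolds}\label{sec:reeb}

\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
Choose charts around $p\in M$ and $f(p)\in M'$ in which $\alpha$ and $\alpha'$ both equal $\theta$. In these charts $f$ is admissible and preserves Lebesgue measure, and both Reeb flows are vertical translations. By the proof of Theorem~\ref{thm:main}, $f$ has the form \eqref{eq:localform} near $p$, with $g$ and $S$ Lipschitz. By \eqref{eq:gS}, $f^*\theta=\epsilon\theta$ almost everywhere. This equation shows that $\epsilon$ does not depend on the charts. It is locally constant, hence constant on $M$.

The conjugacy holds for short times by \eqref{eq:localform}, and therefore along entire orbits. Applying the same argument to $f^{-1}$ shows that $f$ is locally bi-Lipschitz for Riemannian metrics.
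\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(1) For positive numbers $a_0,\dots,a_n$, restrict $\frac12\sum_j(x_j\ud y_j-y_j\ud x_j)$ to the ellipsoid $\sum_j|\zeta_j|^2/a_j=1$ in $\mathbb C^{n+1}$, where $\zeta_j=x_j+iy_j$. Radial projection turns this into a contact form for the standard structure on $S^{2n+1}$. By Stokes' theorem its total mass is $\pi^{n+1}a_0\cdots a_n$. Its Reeb flow is $\zeta_j\mapsto e^{2it/a_j}\zeta_j$, whose shortest closed orbit has period $\pi\min_ja_j$.

Take $(a_0,\dots,a_n)=(s,s^{-1},1,\dots,1)$ with $0<s\le1$. The mass does not depend on $s$, and the shortest period is $\pi s$. By Theorem~\ref{thm:reeb}, different values of $s$ give inequivalent measures.

(2) Let $m=\dim N$. The unit tangent bundles have dimension $2m-1\ge5$, so the homeomorphism is admissible. The Reeb flows of the Liouville forms are the geodesic flows. By Theorem~\ref{thm:reeb} they have equal topological entropy. By Manning's theorem \cite{Manning}, in negative curvature this entropy equals the volume entropy $\ent$. The Liouville measures have equal mass, so $\vol(N)=\vol(N')$.

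Since $m\ge3$, each manifold has the same fundamental group as its unit tangent bundle. Both manifolds are aspherical, so they are homotopy equivalent. In this situation Besson, Courtois, and Gallot \cite{BCG} proved that
\[
\ent(N')^m\vol(N')\ge\ent(N)^m\vol(N),
\]
with equality only if $N'$ is homothetic to $N$. Here equality holds and the volumes agree, so the manifolds are isometric.
\end{proof}

\section{The prescribed Jacobian equation}\label{sec:jacobian}

To apply Lemma~\ref{lem:onesign} when $n\ge2$, we need to know that the sign is constant. This follows from Theorem~\ref{thm:main} by blowing up.

\begin{lemma}\label{lem:sign}
Let $n\ge2$, and let $f$ be quasiconformal on a connected open set $U$. If $J_f$ is continuous and positive, then $J^H_f$ has constant sign.
\end{lemma}
\begin{proof}
Let $B\subset U$ be a closed ball with a neighborhood on which $f$ is bi-Lipschitz, and let $\zeta(p,t)=z(f(p)^{-1}f(pZ^t))$. We claim that $\zeta$ has no zeros in $B\times(0,t_0)$ for some $t_0>0$.

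Otherwise there are $p_k\to p\in B$ and $r_k\to0$ with $\zeta(p_k,r_k^2)=0$. The maps
\[
f_k(q)=s_{1/r_k}\big(f(p_k)^{-1}f(p_k\,s_{r_k}(q))\big)
\]
are uniformly bi-Lipschitz on balls that exhaust $\HH_n$, and they fix $\0$. A subsequence converges to a bi-Lipschitz embedding $f_\infty$ of $\HH_n$ with $z(f_\infty(Z^1))=0$. The Jacobians $J_{f_k}$ converge locally uniformly to $J_f(p)$, so $f_\infty$ has constant Jacobian by Lemma~\ref{lem:volume}. Theorem~\ref{thm:main} then gives $f_\infty(Z^1)=Z^c$ with $c\ne0$, a contradiction.

The function $\zeta$ is continuous and $B\times(0,t_0)$ is connected, so $\zeta$ has one sign there. By \eqref{eq:sign}, $J^H_f$ has that sign almost everywhere on $B$. The lemma follows because $U$ is connected.
\end{proof}

For existence we need the flow of $R_w$. The Lipschitz estimate below is of the type proved by Kor\'anyi and Reimann \cite{KR}.

\begin{lemma}\label{lem:flow}
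Let $w\in C^{1,1}_H(\HH_n)$ be positive and equal to $1$ outside a compact set. Then $R_w$ has exactly one integral curve through each point. Its flow $\phi^t$ is defined for all times and preserves $w\ud p$. There is a $C=C(w)$ such that $\phi^t$ is $e^{C|t|}$--bi-Lipschitz, and $J^H_{\phi^t}>0$ almost everywhere.
\end{lemma}
\begin{proof}
The field $R_w$ is continuous and equals $Z$ outside a compact set, so complete integral curves exist by Peano's theorem. Let $p(t)$ and $q(t)$ be two of them, and write $p^{-1}q=(\xi,\zeta)$. From \eqref{eq:ode} and the group law,
\[
\dot\xi=c(q)-c(p),\qquad
\dot\zeta=h(q)-h(p)-\tfrac12\big(\nabla h(p)+\nabla h(q)\big)\cdot\xi .
\]
Let $M$ be the Lipschitz constant of $\nabla h$. Then $|\dot\xi|\le Md(p,q)$. If $\gamma$ is a shortest horizontal curve from $p$ to $q$, then $h(q)-h(p)=\int_\gamma\nabla h\cdot\mathrm dx$ and $\xi=\int_\gamma\mathrm dx$. Consequently
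\begin{equation}\label{eq:zeta}
|\dot\zeta|\lesssim Md(p,q)^2 .
\end{equation}
Since $d(p,q)^4=|\xi|^4+16\zeta^2$, we get $\big|\frac{\mathrm d}{\mathrm dt}d(p,q)^4\big|\lesssim Md(p,q)^4$. Gr\"onwall's inequality gives uniqueness and the bi-Lipschitz bound.

Next take $q(0)=p(0)Z^s$ with $s>0$. By \eqref{eq:zeta}, $\zeta(t)\ge s/2$ for $|t|\le t_0$, where $t_0>0$ depends only on $M$ and $n$. By \eqref{eq:sign}, $J^H_{\phi^t}>0$ for these $t$, and then for all $t$ by composition.

Finally, let $h_k$ be mollifications of $h$, and put $w_k=h_k^{-(n+1)}$. Then $w_k\to w$ and $R_{w_k}\to R_w$ uniformly. Since the limit equation has unique solutions, the flows converge locally uniformly. The flow of $R_{w_k}$ preserves $w_k\ud p$, so $\phi^t$ preserves $w\ud p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jacobian}]
Part (\ref{it:char}) follows from Lemmas~\ref{lem:onesign} and~\ref{lem:sign}.

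We turn to part (\ref{it:global}). Suppose that $w=J_f$ for an admissible homeomorphism $f$ of $\HH_n$. By part (\ref{it:char}) and Lemma~\ref{lem:flow}, every orbit of $R_w$ is the preimage under $f$ of a vertical line. So no orbit is bounded.

Conversely, suppose that no orbit is bounded. Choose $T$ so that $\supp(w-1)$ lies in the interior of the cylinder $P=\{|x|\le T,\ |z|\le T\}$. An orbit can enter $P$ only through the bottom and leave only through the top, after which it never returns. So each orbit spends an interval of time in $P$, possibly empty. The lengths of these intervals are bounded by some $\ell<\infty$. Otherwise the midpoints of longer and longer orbit segments in $P$ would accumulate at a point whose whole orbit lies in $P$.

For $s\ge0$, let $H_s=\{z<s-T\}$ and $G_s(p)=\phi^s(pZ^{-s})$. The backward flow is vertical on $H_0$, so $G_{s'}=G_s$ on $H_s$ whenever $s'\ge s$. We may therefore define $G\from\HH_n\to\HH_n$ by $G=G_s$ on $H_s$. This map is injective, continuous, and open. It is the identity on $H_0$, and
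\begin{equation}\label{eq:wave}
G(pZ^t)=\phi^t(G(p)).
\end{equation}
Every orbit lies in $H_0$ at sufficiently negative times, so \eqref{eq:wave} shows that $G$ is onto.

If $z(p)>\ell-T$, then the orbit of $G(p)$ crossed the level $z=-T$ more than $\ell$ units of time ago. Its future avoids $P$, and so $G(pZ^t)=G(p)Z^t$ for $t\ge0$. Thus near any point, $G$ is a composition of $\phi^{\ell+1}$ with vertical translations. By Lemma~\ref{lem:flow}, $G$ and $G^{-1}$ are locally Lipschitz with a uniform constant, and $J_G^H>0$. Since $d$ is comparable to a length metric, $G$ is bi-Lipschitz.

Let $E\subset H_s$ be a Borel set. The flow preserves $w\ud p$, and $w=1$ on $H_0$, so
\[
\int_{G(E)}w=\int_{EZ^{-s}}w=|E| .
\]
Hence $f=G^{-1}$ is an admissible bi-Lipschitz homeomorphism with $J_f=w$.

For part (\ref{it:local}), a left translation of the source and a dilation of the target reduce us to the case where the point is $\0$ and $h(\0)=1$. Let $\chi$ be a smooth cutoff function supported in the unit ball and equal to $1$ near $\0$. For small $r$ put
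\[
\tilde h=1+(\chi\circ s_{1/r})(h-1),\qquad \tilde w=\tilde h^{-(n+1)} .
\]
Then $\tilde h=1+O(r)$, while $\nabla\tilde h$ is bounded independently of $r$ and vanishes where $|x|>r$. By \eqref{eq:ode}, $\dot z=1+O(r)$ along the orbits of $R_{\tilde w}$. For small $r$ no orbit is bounded, so part (\ref{it:global}) applies to $\tilde w$. This function equals $w$ near $\0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(1) Let $w=h^{-(n+1)}$, where
\[
h=h(x_1)=1+\sum_{k\ge1}4^{-k}\sin(2^kx_1).
\]
Then $w\in C^{1,\beta}$ for all $\beta<1$. The derivative $h'$ is nowhere differentiable \cite{Hardy}, so it is not Lipschitz on any interval. By \eqref{eq:ode}, along any integral curve of $R_w$ the coordinate $x_1$ is constant and $\dot x_{n+1}=-h'(x_1)$.

Suppose that $w=J_f$ on some connected open set, with $f$ admissible. Then $f$ is locally bi-Lipschitz. For a small fixed $t\neq0$, the map $p\mapsto f^{-1}(f(p)Z^{\epsilon t})$ is defined and Lipschitz on some ball. By Theorem~\ref{thm:jacobian}.(\ref{it:char}), its $(n+1)$-st coordinate is $x_{n+1}-th'(x_1)$. Restricting to an integral curve of $X_1$ shows that $h'$ is Lipschitz on an interval, a contradiction.

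(2) Choose $\chi_0,\chi_1\in C_c^\infty((-1,1))$ with $\chi_0=1$ near $0$, $\chi_1(0)=0$, and $\chi_1'(0)=2$. For small $\eta>0$, let
\[
h(x,z)=1+\eta\,\chi_1\Big(\frac{|x|-1}{\eta}\Big)\chi_0(z),\qquad w=h^{-(n+1)}.
\]
As $\eta\to0$, $w\to1$ uniformly with bounded Euclidean gradient, hence in $C^\beta$ for every $\beta<1$. On the sphere $\{|x|=1,\ z=0\}$ we have $h=1$ and $\nabla h=2x$. There \eqref{eq:ode} reads $\dot x_i=2\sum_j\omega_{ij}x_j$ and $\dot z=1-\frac12\nabla h\cdot x=0$. So the sphere consists of periodic orbits, and Theorem~\ref{thm:jacobian}.(\ref{it:global}) applies.
\end{proof}

\subsection{Comparison with previous works}\label{sec:previous}
For smooth maps, Theorem~\ref{thm:reeb} is the classical fact that a diffeomorphism preserving a contact form preserves its Reeb field. M\"uller and Spaeth \cite{MS} studied the corresponding question for uniform limits of contact diffeomorphisms whose conformal factors converge uniformly. We assume no smooth approximation. For $1$--quasiconformal maps of contact manifolds, smoothness was proved by Capogna, Citti, Le Donne, and Ottazzi \cite{CCLO}. Here the distortion is arbitrary, and the maps need not be $C^1$.

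Lifts of Lipschitz maps of the plane were studied by Balogh, Hoefer-Isenegger, and Tyson \cite{BHT}. Xie \cite{Xie} showed that a quasiconformal map of $\HH_n$ that permutes vertical lines is bi-Lipschitz, and Lemma~\ref{lem:descend} is a version of these results. They take the preservation of vertical lines as a hypothesis, while Theorem~\ref{thm:main} derives it from the Jacobian.

Deducing rigidity from weak differential identities for the Pansu differential is the method of Kleiner, M\"uller, and Xie \cite{KMX,KMXrumin}. The computation in Lemma~\ref{lem:onesign} is a form of the Piola identity. The equations $D_j=0$ express the closedness of a form of degree $2n-1$ in Rumin's complex, and \eqref{eq:identity} is related to the K\"ahler-type identities of \cite{Rumin}. What appears to be new is their use to recover the Reeb flow from the measure, and the argument that removes the sign.

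Burago and Kleiner \cite{BK} and McMullen \cite{McMullen} found bounded densities in Euclidean space that are not bi-Lipschitz Jacobians. Dymarz, Kelly, Li, and Lukyanenko \cite{DKLL} extended this to Carnot groups. Those densities oscillate at infinitely many scales. The obstructions in Proposition~\ref{prop:sharp} have a different origin and apply to $C^{1,\beta}$ and to smooth densities. All our results concern the exact equation $J_f=w$. They do not answer the question of which weights are \emph{comparable} to a quasiconformal Jacobian; for that problem in $\HH_1$, see \cite{Austin}.

\section{Vertical curves and lattices}\label{sec:curves}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Both conditions, and the constant $K$, are unchanged when $f$ is composed on either side with left translations and dilations.

(1) Suppose that the statement fails for some $\lambda$. After normalizing, we find $\frac1k$--balanced $K$--quasiconformal maps $f_k$ with $f_k(\0)=\0$, $\|f_k(Z^1)\|=1$, and $f_k(Z^1)\notin\VCone_\lambda$. By (Q5) we may assume that $f_k$ converges to a quasiconformal map $f$. By Lemma~\ref{lem:volume}, $|f(B)|=|f(B')|$ for intersecting balls of equal radius, and hence for all balls of equal radius. By Lebesgue's differentiation theorem, $J_f$ is constant. Theorem~\ref{thm:main} gives $f(Z^1)=Z^c$ with $c\neq0$. This point is in the interior of $\VCone_\lambda$, a contradiction.

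(2) Suppose that the statement fails for some $\delta$, and let $B$ be the unit ball. After normalizing as in (Q5), we find $K$--quasiconformal maps $f_k$ that send vertical lines to $k$--vertical curves, and points $q_k$ with $\|q_k\|\le2$, such that
\[
|f_k(B)|>(1+\delta)|f_k(q_kB)| .
\]
Pass to a subsequence with $f_k\to f$ and $q_k\to q$. Lemma~\ref{lem:volume} gives $|f(B)|\ge(1+\delta)|f(qB)|$. On the other hand, $\bigcap_\lambda\VCone_\lambda=\langle Z\rangle$, so $\pi\circ f$ does not depend on $z$. By Lemma~\ref{lem:descend}, $J_f$ is constant, a contradiction.
\end{proof}

When the horizontal Jacobian is pointwise close to $1$, compactness can be replaced by an estimate.

\begin{prop}\label{prop:quant}
For each $n\ge1$ there is a $c>0$ with the following property. Let $f$ be an $L$--bi-Lipschitz homeomorphism of $\HH_n$ with $|J^H_f-1|\le\delta$ almost everywhere, where $0<\delta\le cL^{-4}$. Then $f$ sends vertical lines to $cL^{-4}\delta^{-1}$--vertical curves.
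\end{prop}
\begin{proof}
Let $F=\pi\circ f$ and $\rho=(J^H_f)^n$. For $v\in C_c^\infty(\HH_n)$, equations \eqref{eq:chain} and \eqref{eq:parts} give $\int\rho\{v,F_i\}=\int\{v\circ f^{-1},x_i\}=0$. Therefore
\[
n\Big|\int F_i\,Zv\Big|=\Big|\int(1-\rho)\{v,F_i\}\Big|\lesssim\delta L\int|\nabla v| .
\]
Fix a smooth probability density $\chi$ supported in the unit ball, and let
\[
F^r(p)=r^{-Q}\int F(q)\,\chi\big(s_{1/r}(p^{-1}q)\big)\ud q .
\]
Then $|F^r-F|\le Lr$, and the estimate above gives $|ZF^r|\lesssim\delta L/r$. Let $t\ne0$ and $(\xi,\zeta)=f(p)^{-1}f(pZ^t)$. Taking $r=\sqrt{\delta|t|}$, we get
\[
|\xi|\lesssim Lr+\delta L|t|/r=2L\sqrt{\delta|t|}.
\]
Also $\|(\xi,\zeta)\|\ge2\sqrt{|t|}/L$, so $|\xi|^2\lesssim L^4\delta\,\|(\xi,\zeta)\|^2$. When $L^4\delta$ is small, this forces $\|(\xi,\zeta)\|^2\le5|\zeta|$. Hence $|\xi|^2\lesssim L^4\delta|\zeta|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
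Word metrics on lattices are bi-Lipschitz equivalent to the restrictions of $d$. Take any $\gamma_k\in\Gamma$ and $r_k\to\infty$ with $Z^{r_k^2}\in\Gamma$. The maps
\[
b_k(p)=s_{1/r_k}\big(b(\gamma_k)^{-1}b(\gamma_k\,s_{r_k}(p))\big)
\]
are uniformly bi-Lipschitz bijections from $s_{1/r_k}\Gamma$ to $s_{1/r_k}\Gamma'$ that fix $\0$. We must show that $\pi(b_k(Z^1))\to0$, and it is enough to do so along a subsequence of each subsequence.

By the Arzel\`a--Ascoli argument, we may assume that there is a bi-Lipschitz homeomorphism $f$ of $\HH_n$ such that $b_k(p_k)\to f(p)$ whenever $p_k\to p$. For $u\in C_c(\HH_n)$, bijectivity gives
\[
r_k^{-Q}\sum_{p\in s_{1/r_k}\Gamma}u(b_k(p))=r_k^{-Q}\sum_{q\in s_{1/r_k}\Gamma'}u(q).
\]
If $V$ and $V'$ are the covolumes of the two lattices, these Riemann sums converge to $V^{-1}\int u\circ f$ and $(V')^{-1}\int u$. So $J_f$ is constant. By Theorem~\ref{thm:main}, $f(Z^1)\in\langle Z\rangle$, and thus $\pi(b_k(Z^1))\to0$.
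\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} G.~Antonelli and R.~Young, \emph{Vertical curves and vertical fibers in the Heisenberg group}, arXiv:2411.00232.

\bibitem{AYcoarea} G.~Antonelli and R.~Young, \emph{Area of H\"older curves and coarea formula on the Heisenberg group}, arXiv:2605.15987.

\bibitem{Austin} A.~D.~Austin, \emph{Logarithmic potentials and quasiconformal flows on the Heisenberg group}, Adv. Math. 364 (2020).

\bibitem{BHT} Z.~M.~Balogh, R.~Hoefer-Isenegger, and J.~T.~Tyson, \emph{Lifts of Lipschitz maps and horizontal fractals in the Heisenberg group}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{BCG} G.~Besson, G.~Courtois, and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. 8 (1998).

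\bibitem{CCLO} L.~Capogna, G.~Citti, E.~Le Donne, and A.~Ottazzi, \emph{Conformality and $Q$-harmonicity in sub-Riemannian manifolds}, J. Math. Pures Appl. 122 (2019).

\bibitem{DM} B.~Dacorogna and J.~Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{DKLL} T.~Dymarz, M.~Kelly, S.~Li, and A.~Lukyanenko, \emph{Separated nets in nilpotent groups}, arXiv:1608.08572.

\bibitem{EH} Y.~Eliashberg and H.~Hofer, \emph{A Hamiltonian characterization of the three-ball}, Differential Integral Equations 7 (1994).

\bibitem{GRZ} H.~Geiges, N.~R\"ottgen, and K.~Zehmisch, \emph{Trapped Reeb orbits do not imply periodic ones}, Invent. Math. 198 (2014).

\bibitem{Hardy} G.~H.~Hardy, \emph{Weierstrass's non-differentiable function}, Trans. Amer. Math. Soc. 17 (1916).

\bibitem{HK} J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).

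\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam, and J.~T.~Tyson, \emph{Sobolev classes of Banach space-valued functions and quasiconformal mappings}, J. Anal. Math. 85 (2001).

\bibitem{KMX} B.~Kleiner, S.~M\"uller, and X.~Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

\bibitem{KMXrumin} B.~Kleiner, S.~M\"uller, and X.~Xie, \emph{Sobolev mappings and the Rumin complex}, preprint (2021).

\bibitem{KR} A.~Kor\'anyi and H.~M.~Reimann, \emph{Foundations for the theory of quasiconformal mappings on the Heisenberg group}, Adv. Math. 111 (1995).

\bibitem{Manning} A.~Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. 110 (1979).

\bibitem{McMullen} C.~T.~McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. 8 (1998).

\bibitem{Moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

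\bibitem{MS} S.~M\"uller and P.~Spaeth, \emph{Topological contact dynamics II: topological automorphisms, contact homeomorphisms, and non-smooth contact dynamical systems}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem{Pansu} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem{Rumin} M.~Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem{Xie} X.~Xie, \emph{Quasiconformal maps on non-rigid Carnot groups}, preprint (2013).

\end{thebibliography}

\end{document}
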